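\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\pf}{\noindent{\bf Proof:} }
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The pluriclosed flow on Inoue, Kodaira\\ and elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The long-time limit of the pluriclosed flow is determined, for arbitrary initial metric, on Inoue surfaces, Kodaira surfaces and minimal non-K\"ahler properly elliptic surfaces. The solution is uniformly asymptotic to an explicit locally homogeneous metric, and after rescaling it collapses to a circle or to the base curve. This proves the geometrization conjectures of Streets for these surfaces. The method is to let the metric and its B-field act on even and odd forms, regarded as spinors for $T\oplus T^*$, and to combine the resulting maximum principles with a monotone volume functional.
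\end{abstract}

\section{Introduction}

The subject of this paper is the pluriclosed flow of Streets and Tian \cite{ST}, an extension of the K\"ahler--Ricci flow to Hermitian metrics with $\partial\db\omega=0$. Every compact complex surface carries such a metric. In \cite{S2} Streets set out a programme in which the flow geometrizes complex surfaces, with a conjectural limit for each class in Kodaira's list. For three of the non-K\"ahler classes the limit is a collapse: $\omega(t)/t$ should converge to a point on a Kodaira surface, to the base curve on a properly elliptic surface, and on an Inoue surface to a circle whose length does not depend on the initial metric. We prove these three conjectures.

\begin{thm}\label{main}
Let $X$ be a Kodaira surface, a minimal non-K\"ahler properly elliptic surface or an Inoue surface. The pluriclosed flow $\omega(t)$ starting at any pluriclosed metric exists for all $t\ge0$, and as $t\to\infty$ it has the following Gromov--Hausdorff limits:
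\begin{itemize}
\item on a Kodaira surface, $\omega(t)/\sqrt t$ converges to the base curve with a flat orbifold metric, so that $\omega(t)/t$ converges to a point
\item on a properly elliptic surface, $\omega(t)/t$ converges to the base orbifold with its metric of curvature $-1$
\item on an Inoue surface, $\omega(t)/t$ converges to a circle, of length $\sqrt{3/2}\,\log\alpha$ for type $S_M$ and $\sqrt2\,\log\alpha$ for type $S^\pm$, where $\alpha>1$ is the real eigenvalue of the matrix defining the surface.
\end{itemize}
\end{thm}

This follows from the sharper Theorem \ref{sharp}, which says that the ratio of $\omega(t)$ to an explicit model tends uniformly to $1$, in the collapsing directions as well as the expanding ones. Hopf surfaces and class VII surfaces with $b_2>0$ are not considered here.

As far as we know, convergence has until now required symmetry or an assumed estimate. Boling \cite{Bo} found the limits for locally homogeneous initial metrics, and Fusi and Vezzoni \cite{FV} treated invariant metrics on Oeljeklaus--Toma manifolds. Streets \cite{S3} dealt with metrics invariant under the fibre of an elliptic bundle. For arbitrary initial metrics, long-time existence on the elliptic surfaces is due to Garcia-Fernandez, Jordan and Streets \cite{GJS}. Streets and Wang \cite{SW} proved it on Oeljeklaus--Toma manifolds, which include $S_M$, and showed that collapse would follow from certain conjectural bounds at infinity. For recent work on K\"ahler backgrounds see \cite{S4}, and for the parallel questions about the Chern--Ricci flow, which reduces to a scalar equation, see \cite{TW,TWY,FTWZ}.

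The pluriclosed flow is a system, and our way of handling it comes from Hitchin's paper \cite{H}. There the even and odd forms are the two spin representations for $T\oplus T^*$, a $2$-form $B$ acts on them by $\exp B$, and a closed $3$-form twists the picture by patching with local B-fields. A pluriclosed metric supplies the closed $3$-form $\partial\omega$, and it is known \cite{S1,GJS} that the induced metric on the twisted holomorphic bundle $T\oplus T^*$ evolves by a Hermitian--Yang--Mills flow. We pass to the spinors. On a surface both spin bundles have rank two, and so the flow becomes a pair of maps to hyperbolic $3$-space satisfying the same equation. The odd one is the conformal class and the even one is the volume form together with the B-field. Comparing these with reference maps, and with each other, gives bounds which are polynomial in $t$.

The second ingredient is also in the spirit of \cite{H}. The metric and B-field combine to give a closed $2$-form in a fixed cohomology class, and this bounds the volume. From the bound we build a monotone functional, a relative of the expander entropy of \cite{FIN} and of the functionals in \cite{L}, and it forces convergence in measure. What remains is to pass from convergence in measure to uniform convergence while the manifold collapses and no curvature bound is known. We do this with a mean value inequality which needs only the polynomial bounds, and which rests on Skoda's monotonicity formula.

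\section{Spinors and the flow}

\subsection{The equation}

Let $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ be a pluriclosed metric on a compact complex surface, with Riemannian metric $2g_{j\bar k}dz^jd\bar z^k$. Define the $(1,0)$-form $\theta$ by $\partial\omega=\theta\wedge\omega$. The pluriclosed flow is
\begin{equation}\label{flow}
\partial_t\omega=i\partial\db\log\det g-i(\partial\bar\theta-\db\theta).
\end{equation}
We write
$$\Delta=g^{j\bar k}\partial_j\partial_{\bar k},\qquad \Box=\partial_t-\Delta,\qquad \langle\varphi,\psi\rangle=g^{j\bar k}\varphi_j\overline{\psi_k}.$$
As shown in \cite{ST}, the flow preserves the pluriclosed condition, and in matrix form it reads
\begin{equation}\label{matrix}
\Box g=-g^{j\bar k}\,\partial_jg\,g^{-1}\,\partial_{\bar k}g+|\theta|^2g.
\end{equation}
In particular $\Box\log\det g=2|\theta|^2$. The definition of $\theta$ gives
\begin{equation}\label{div}
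\partial_j(g^{j\bar k}\det g)=g^{j\bar k}\theta_j\det g,\qquad
\int (g^{j\bar k}\partial_{\bar k}\varphi_j)\,\omega^2=-\int\langle\varphi,\theta\rangle\,\omega^2
\end{equation}
for any $(1,0)$-form $\varphi$. Since $\partial\db\omega=0$, both integrals vanish when $\varphi$ is $\partial$-exact.

We shall need a gradient estimate for the heat equation (compare \cite{S1}).

\begin{lem}\label{grad}
If $\Box F=0$ for $t\ge s$ and $0\le F\le1$, then $|\partial F|^2\le 1/(2(t-s))$.
\end{lem}

\pf Let $\nabla$ be the Chern connection and $T_{jk\bar l}=\partial_jg_{k\bar l}-\partial_kg_{j\bar l}$ its torsion. In a unitary frame
$$\nabla_jF_{k\bar j}=\partial_k\Delta F-T_{jk\bar l}F_{l\bar j},\qquad \sum_{j,l}|T_{jk\bar l}F_{\bar k}|^2=|\theta|^2|\partial F|^2.$$
The Bochner formula and (\ref{matrix}) then give
$$-\Box|\partial F|^2=|\nabla\partial F|^2+\sum_{j,l}\bigl|F_{l\bar j}-\overline{T_{jk\bar l}F_{\bar k}}\bigr|^2\ge0.$$
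Now apply the maximum principle to $2(t-s)|\partial F|^2+F^2$.

\subsection{Even and odd spinors}

Take local coordinates $(z^1,z^2)=(w,z)$. The pluriclosed condition says that locally
$$T_{12\bar k}=\partial_{\bar k}B$$
for a function $B$, defined up to a holomorphic function. Thus $B\,dw\wedge dz$ is a local B-field for the torsion. This relation is preserved along the flow if
\begin{equation}\label{Bflow}
\partial_tB=-(\partial_1\theta_2-\partial_2\theta_1).
\end{equation}

As in \cite{H}, the spinors for $T\oplus T^*$ are the even and odd forms, tensored with $K^{-1/2}$. Here $T$ is the holomorphic tangent bundle and $K$ the canonical bundle. We give a spinor $\varphi$ the $g$-norm of $\exp(B\,dw\wedge dz)\wedge\varphi$. For $H>0$ and $Z\in\C$ put
$$G(H,Z)=\frac1H\begin{pmatrix}H^2+|Z|^2&Z\\ \bar Z&1\end{pmatrix}.$$
This identifies the upper half-space with the positive Hermitian matrices of determinant one. The metric on even spinors is $G(\tilde\rho,B)$, where $\tilde\rho=\sqrt{\det g}$. The odd spinors form the bundle $T^*\otimes K^{-1/2}\cong T\otimes K^{1/2}$, with metric $g/\tilde\rho$, and we define $\tilde h,\tilde\xi$ by
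$$g/\tilde\rho=G(\tilde h,\tilde\xi).$$

\begin{prp}\label{spin}
Both pairs $(H,Z)=(\tilde\rho,B)$ and $(\tilde h,\tilde\xi)$ satisfy
\begin{equation}\label{system}
\Box\log H=\frac{|\db Z|^2}{H^2},\qquad \Box Z=-2g^{j\bar k}\,\partial_j\log H\,\partial_{\bar k}Z.
\end{equation}
\end{prp}

\pf Computing the entries at a point where $Z=0$, which can be arranged by adding a constant, we see that (\ref{system}) is equivalent to
\begin{equation}\label{HYM}
\Box G=-g^{j\bar k}\,\partial_jG\,G^{-1}\,\partial_{\bar k}G
\end{equation}
for $G=G(H,Z)$. Since $\Box\log\tilde\rho=|\theta|^2$, equation (\ref{matrix}) says that $g/\tilde\rho$ satisfies (\ref{HYM}).

For the even pair we have $\theta_1=g^{2\bar k}\partial_{\bar k}B$ and $\theta_2=-g^{1\bar k}\partial_{\bar k}B$. Hence $|\theta|^2=|\db B|^2/\tilde\rho^2$, which is the first equation. Also (\ref{Bflow}) becomes $\partial_tB=\partial_j(g^{j\bar k}\partial_{\bar k}B)$. Expand this using (\ref{div}). The term $g^{j\bar k}\theta_j\partial_{\bar k}B=-\theta_1\theta_2+\theta_2\theta_1$ vanishes, and the second equation remains.

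\vskip .25cm
Note that (\ref{system}) is preserved by $(H,Z)\mapsto(|c|H,cZ)$ for a constant $c\ne0$. The next lemma is the usual comparison inequality for Hermitian--Yang--Mills flows \cite{Si}.

\begin{lem}\label{compare}
Let $(H,Z)$ satisfy (\ref{system}) and let $(\hat H,\hat Z)$ be any smooth pair with $\hat H>0$. Then, with a universal constant $C$,
\begin{multline*}
\Box\log\frac{H^2+\hat H^2+|Z-\hat Z|^2}{H\hat H}\\
\le C\left|\Box\log\hat H-\frac{|\db\hat Z|^2}{\hat H^2}\right|
+\frac C{\hat H}\left|\Box\hat Z+2g^{j\bar k}\partial_j\log\hat H\,\partial_{\bar k}\hat Z\right|.
\end{multline*}
\end{lem}

\pf The argument of the logarithm is $\tau=\tr(\hat G^{-1}G)$, where $\hat G=G(\hat H,\hat Z)$. Equation (\ref{HYM}) is invariant under holomorphic changes of frame, so at a given point we may assume $\hat G=1$ and $\partial\hat G=0$. There
$$\Box\tau=-D-\tr(G\,\Box\hat G),\qquad D=g^{j\bar k}\tr(\partial_jG\,G^{-1}\partial_{\bar k}G),$$
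and $|\partial\tau|^2\le\tau D$ by Cauchy--Schwarz. So $\Box\log\tau\le|\Box\hat G|$. In this frame $\Box\hat G$ is the error term in (\ref{HYM}) for $\hat G$, whose entries are given by the two expressions in the statement.

\section{The surfaces}

\subsection{Models}

After passing to a finite unramified Galois cover, each surface in Theorem \ref{main} is of one of the four types below (see \cite{BHPV,Br,In,Wa}; the forms are classical and may be found in \cite{TW}). The universal cover is $\C\times\C$ in the first case and $\HH\times\C$ in the others, with coordinates $(w,z)$. Write $w=x+iy$, and put $\eta=dw$ in the first case and $\eta=dw/y$ in the others.

\vskip .25cm
\noindent{\bf Examples:}

\noindent 1. Types $(K)$ and $(E)$ are the non-K\"ahler principal elliptic bundles over a curve of genus $1$ and of genus at least $2$ respectively. We call these the \emph{elliptic types}. Choose a connection form $\zeta$ of type $(1,0)$ with harmonic curvature, scaled so that $d\zeta=i\eta\wedge\bar\eta$. Then $\zeta=dz+\xi^0dw$, with $\xi^0=-i\bar w$ for $(K)$ and $\xi^0=2/y$ for $(E)$.

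\noindent 2. The Inoue surface $S_M$ is the quotient by a lattice of translations in $\R\times\C$ and a map $(w,z)\mapsto(\alpha w,\alpha'z)$ with $\alpha|\alpha'|^2=1$. Put $\zeta=\sqrt y\,dz$ and $\xi^0=0$.

\noindent 3. The Inoue surface $S^+$ is the quotient by a Heisenberg lattice of maps $(w,z)\mapsto(w+r_1,z+r_2w+r_3)$, with $r_j$ real, and a map $(w,z)\mapsto(\alpha w,z+z_0)$. With $m=\im z_0/\log\alpha$, put $\xi^0=-(\im z-m\log y)/y$ and $\zeta=dz+\xi^0dw$. The surfaces $S^-$ are doubly covered by these.

\vskip .25cm
In each case the deck transformations preserve $\eta$ and $\zeta$ up to a phase. So
$$\omega_B=i\eta\wedge\bar\eta,\qquad\omega_F=i\zeta\wedge\bar\zeta,\qquad\mu=\omega_B\wedge\omega_F$$
are defined on $X$, and $\omega_B$ is exact. \emph{We divide all integrals over $X$ by $\int\mu$}, so that $\mu$ is a probability measure.

Direct calculation gives $T_{12\bar k}=\partial_{\bar k}B^0$ for the form $\omega_F$, with $B^0$ as in the table below. Thus $\omega_F$ is pluriclosed. Moreover
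\begin{equation}\label{torsion}
\partial\omega_F=c_1\,\eta\wedge\omega_F+c_2\,\zeta\wedge\omega_B.
\end{equation}
For the elliptic types $(c_1,c_2)=(0,-i)$. For Inoue surfaces $c_1\eta=\partial\log y$, so $|c_1|=1/2$, while $c_2=0$ for $S_M$ and $c_2=im/2$ for $S^+$.

Given a solution of the flow, set $\kappa=\int\omega\wedge\omega_B>0$. This is independent of $t$, by (\ref{dotomega}) below. The table also defines two local weights, a constant $\sigma$ for which $i\partial\db\log\varrho^{ev}=\sigma\omega_B/2$, and a function $A(t)$.
$$
\begin{array}{c|ccccc}
 &B^0&\varrho^{ev}&\varrho^{od}&\sigma&A(t)\\ \hline
(K)&-\xi^0&1&1&0&2\sqrt{\kappa(1+t)}\\
(E)&-\xi^0&y^{-1}&y^{-1}&1/2&(1+t)/2\\
S_M&\bar z/2i&y^{-1/2}&y^{-3/2}&1/4&3(1+t)/4\\
S^+&\xi^0+2m/y&y^{-1}&y^{-1}&1/2&1+t
\end{array}
$$
Our model metric is
$$\hat\omega(t)=A(t)\,\omega_B+\kappa\,\omega_F.$$

\begin{thm}\label{sharp}
On a surface of any of these four types, the flow starting at any pluriclosed metric exists for all time, and
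$$(1-\epsilon(t))\,\hat\omega(t)\le\omega(t)\le(1+\epsilon(t))\,\hat\omega(t)$$
where $\epsilon(t)\to0$ as $t\to\infty$.
\end{thm}

The elliptic types fibre over the base curve, and an Inoue surface fibres over the circle $\R/(\log\alpha)\Z$ by the function $\log y$. These maps are Riemannian submersions for $\hat\omega(t)$, where the base has the metric $A\omega_B$ in the first case and $2A(d\log y)^2$ in the second.

\begin{lem}\label{fibres}
For $t\ge1$ the fibres have $\hat\omega(t)$-diameter $O(1)$ for the elliptic types and $O(t^{1/4})$ for Inoue surfaces.
\end{lem}

\pf The elliptic case is clear. A fibre of an Inoue surface is the quotient of a level set of $y$ by the lattice, and the levels $y$ and $\alpha y$ give the same fibre. So we may take $y$ comparable to $t^{1/4}$. Up to a factor of two the induced metric is
$$Ay^{-2}dx^2+\kappa y|dz|^2\qquad\mbox{or}\qquad Ay^{-2}dx^2+\kappa y^2(d\xi^0)^2+\kappa(d\re z+\xi^0dx)^2.$$
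In the coordinates $(x,z)$, respectively $(x,\xi^0,\re z)$, the action of the lattice does not depend on $y$. So the metric is at most $Ct^{1/2}$ times a fixed metric on a fixed compact $3$-manifold.

\vskip .25cm
Theorem \ref{sharp} and Lemma \ref{fibres} give the limits in Theorem \ref{main} for our four types. The deck group of the finite cover preserves the fibration and $\omega_B$, so the limits for the remaining surfaces are the corresponding quotients. The rest of the paper proves Theorem \ref{sharp}. Constants $C,c>0$ may depend on $X$ and $\omega(0)$, but not on time.

\subsection{The B-field}

Write the solution as
$$\omega=a\,i\eta\wedge\bar\eta+e\,i(\zeta+\xi\eta)\wedge\overline{(\zeta+\xi\eta)}.$$
Then $a$, $e$ and $|\xi|$ are functions on $X$, and
$$\omega^2=2ae\,\mu,\qquad\omega\wedge\omega_B=e\,\mu,\qquad\omega\wedge\omega_F=(a+e|\xi|^2)\,\mu.$$
We put
$$f=\log(ae),\qquad\rho=\sqrt{ae},\qquad h=\sqrt{a/e},$$
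$$u=|\eta|^2=\frac1a=\frac1{\rho h},\qquad p=|\zeta|^2=\frac{h^2+|\xi|^2}{\rho h}.$$
Since $\det g=e^f(\varrho^{ev})^2$, where $e^f$ denotes the exponential, the flow takes the global form
\begin{equation}\label{dotomega}
\partial_t\omega=\sigma\omega_B+i\partial\db f-i(\partial\bar\theta-\db\theta),\qquad\Box f=2|\theta|^2+\sigma u.
\end{equation}

\begin{lem}\label{Bfield}
There is a global $(2,0)$-form $\beta\varrho^{ev}dw\wedge dz$, depending on $t$, such that $B=\kappa B^0+\varrho^{ev}\beta$ satisfies $T_{12\bar k}=\partial_{\bar k}B$ and (\ref{Bflow}). Moreover
\begin{equation}\label{Bnorm}
\int|\beta|^2\mu=\kappa\int\omega\wedge\omega_F-\int ae\,\mu+const.
\end{equation}
\end{lem}

\pf To find $\beta$ at $t=0$ we must show that $\partial\omega-\kappa\partial\omega_F$ is $\db$-exact. By Serre duality it is enough to pair it with $H^{0,1}(X)$. Since $b_1$ is odd, $h^{0,1}=h^{1,0}+1$ and holomorphic $1$-forms are closed \cite{BHPV}. Their conjugates therefore pair to zero with any $\partial$-exact form.

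Let $\gamma$ be $\bar\zeta$ for the elliptic types and $\db\log y$ for Inoue surfaces. It is $\db$-closed, and $\partial\gamma$ is a non-zero multiple of $\omega_B$. So $\gamma$ pairs non-trivially with $\partial\omega_F$, and hence spans the remaining direction in $H^{0,1}$. It pairs to zero with $\partial\omega-\kappa\partial\omega_F$ by the definition of $\kappa$.

Now evolve $\beta$ by (\ref{Bflow}), and consider the real $2$-form
$$\Phi=\omega-\kappa\omega_F+2\re(-i\beta\varrho^{ev}dw\wedge dz).$$
It is closed at $t=0$, and
$$\partial_t\Phi=\sigma\omega_B+i\partial\db f+i\,d(\theta-\bar\theta)$$
is exact. So $\Phi$ remains closed, which is the relation $T_{12\bar k}=\partial_{\bar k}B$. Its cohomology class is constant, and the constancy of $\int\Phi^2$ is (\ref{Bnorm}).

\vskip .25cm
The two spinor metrics are now
\begin{equation}\label{normalize}
(\tilde\rho,B)=(\varrho^{ev}\rho,\ \kappa B^0+\varrho^{ev}\beta),\qquad(\tilde h,\tilde\xi)=(\varrho^{od}h,\ \xi^0+\varrho^{od}\xi).
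\end{equation}
From here on $(H,Z)$ stands for either the \emph{even pair} $(\rho,\beta)$ or the \emph{odd pair} $(h,\xi)$. In both cases $H$ and $|Z|$ are functions on $X$.

\section{The maximum principle}

\subsection{Subsolutions}

By (\ref{system}) and (\ref{normalize}),
\begin{equation}\label{super}
\Box\log H\ge\Delta\log\varrho\ge0
\end{equation}
where $\varrho$ is the corresponding weight. So $\rho,h\ge c$. Except for type $(K)$ we have $\varrho^{ev}\varrho^{od}=y^{-2}$, and adding the two inequalities gives $\Box\log a\ge1/(2a)$. Hence
\begin{equation}\label{schwarz}
a\ge c+t/2\qquad\mbox{for $(E)$, $S_M$ and $S^+$.}
\end{equation}

For three of the types the two spin bundles can be compared with each other.

\begin{lem}\label{ebound}
For types $(K)$, $(E)$ and $S^+$ we have $c\le e\le C$.
\end{lem}

\pf Both $(\tilde\rho,B)$ and $(\kappa\tilde h,\pm\kappa\tilde\xi)$ solve (\ref{system}). Take the minus sign for the elliptic types, and the plus sign for $S^+$. The table shows that the terms in $\xi^0$ cancel in $B\mp\kappa\tilde\xi$. So the function in Lemma \ref{compare} is the logarithm of
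$$\frac{\rho^2+\kappa^2h^2+|\beta\mp\kappa\xi+2\kappa m|^2}{\kappa\rho h},$$
where $m=0$ for the elliptic types. This is globally defined on $X$. The right hand side in Lemma \ref{compare} vanishes, so the function is bounded above. It is at least $e/\kappa+\kappa/e$.

\vskip .25cm
For a constant $\Lambda$, bounded below by some fixed $c>0$, and for either pair, put
$$F_\Lambda=\log\frac{H^2+|Z|^2+\Lambda^2}{H}.$$

\begin{lem}\label{balls}
We have
$$\Box F_\Lambda\le\begin{cases}Cu/\Lambda^2&\mbox{for $(K)$,}\\ Cu&\mbox{for $(E)$, and for the odd pair on $S_M$,}\\ C(u+p/\Lambda^2)&\mbox{in the remaining cases.}\end{cases}$$
\end{lem}

\pf Apply Lemma \ref{compare} with $\hat H=\Lambda\varrho$ and with $\hat Z=\kappa B^0$ or $\xi^0$. Then $\Box F_\Lambda$ is at most a constant times
$$|\Delta\log\varrho|+\frac{|\db\hat Z|^2}{\Lambda^2\varrho^2}+\frac{|\Delta\hat Z|+|\partial\log\varrho|\,|\db\hat Z|}{\Lambda\varrho}.$$
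For $(K)$ only the middle term is present, and $\db\hat Z$ is a constant multiple of $\bar\eta$. In the other cases $|\Delta\log\varrho|+|\partial\log\varrho|^2\le Cu$.

For $(E)$, the forms $\varrho^{-1}\db\hat Z$ and $\varrho^{-1}\partial\db\hat Z$ are constant multiples of $\bar\eta$ and $\eta\wedge\bar\eta$. On $S_M$ we have $\hat Z=0$ for the odd pair, while for the even pair $\varrho^{-1}\db\hat Z=\kappa\bar\zeta/2i$ and $\Delta\hat Z=0$. On $S^+$,
$$y\,\db\xi^0=(\bar\zeta-m\bar\eta)/2i,\qquad y\,\db B^0=(\bar\zeta+m\bar\eta)/2i.$$
It follows that $y\,\partial\db\hat Z$ is a constant combination of $\eta\wedge\bar\eta$, $\eta\wedge\bar\zeta$ and $\zeta\wedge\bar\eta$, so $y|\Delta\hat Z|\le C(u+\sqrt{up})$. The lemma follows.

\subsection{Polynomial bounds}

We measure the size of the solution by
$$N(t)=\max\left\{1,\ \sup_X\frac{\rho^2+|\beta|^2}{\rho\sqrt A},\ \sup_X\frac{h^2+|\xi|^2}{h\sqrt A}\right\}.$$

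\begin{lem}\label{doubling}
Suppose that $\rho,h\ge c\sqrt A$ throughout the interval of existence. Then
\begin{equation}\label{error}
\Box F_\Lambda\le\frac C{1+t}\left(1+\frac{AN}{\Lambda^2}\right),
\end{equation}
and there is a constant $C_1$ such that $N(t)\le C_1N(s)$ for $s\le t\le2s+1$.
\end{lem}

\pf The hypothesis gives $u\le C/A$ and $p\le CN$. So (\ref{error}) follows from Lemma \ref{balls}, since $A^2$ is a multiple of $1+t$ for $(K)$ and $A$ is a multiple of $1+t$ otherwise.

Take $\Lambda^2=A(s)N(s)$. At time $s$ we have $\exp F_\Lambda\le C_0\sqrt{A(s)}\,N(s)$ for both pairs, with $C_0\ge1$. As long as $N(t)\le3C_0N(s)$ and $t\le2s+1$, (\ref{error}) gives $\Box F_\Lambda\le C/(1+s)$, and therefore
$$N(t)\le C_0N(s)\exp\bigl(C(t-s)/(1+s)\bigr).$$
By continuity $N(t)\le2C_0N(s)$ for $t-s\le c_0(1+s)$, with a fixed $c_0>0$. Now repeat this a bounded number of times.

\begin{prp}\label{poly}
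The flow exists for all time, and $H$, $1/H$ and $|Z|$ are at most $C(1+t)^C$ for both pairs.
\end{prp}

\pf We know that $H\ge c$. For $(E)$ and $S^+$, the hypothesis of Lemma \ref{doubling} follows from (\ref{schwarz}) and Lemma \ref{ebound}. So $N$ grows at most polynomially.

For $(K)$ we have $u\le C$. On $[0,t_1]$ take $\Lambda^2=1+t_1$ in Lemma \ref{balls}. Then $\sup F_\Lambda$ increases by at most a constant, which gives a polynomial bound.

For $S_M$ we have $u\le C/(1+t)$. Taking $\Lambda=1$ bounds the odd pair polynomially, and hence $p\le C(1+t)^{C_2}$ for some $C_2$. For the even pair on $[0,t_1]$ take $\Lambda^2=(1+t_1)^{C_2+1}$. Again $\Box F_\Lambda\le C/(1+t)$.

Thus on any finite interval $\omega(t)$ is uniformly equivalent to $\omega(0)$, and the $(2,0)$-form which evolves by (\ref{Bflow}) is bounded. By the regularity theorem of \cite{S1,JS} (see also \cite{GJS}), these two conditions imply that a solution of the pluriclosed flow on a compact manifold extends smoothly past the interval.

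\section{The volume functional}

\subsection{Monotonicity}

Consider the three quantities
$$V=\frac1\kappa\int ae\,\mu,\qquad M=C_*+\int\omega\wedge\omega_F,\qquad R=\int f\,\mu.$$
By (\ref{Bnorm}) we can fix the constant $C_*\ge0$ so that $V\le M$ for all $t$. Jensen's inequality gives $R\le\log(\kappa V)$. Therefore the functional
\begin{equation}\label{functional}
\mathcal L=2\log M-\log V-R=2\log\frac MV+(\log V-R)
\end{equation}
is bounded below.

To compute its derivative we introduce two approximations to $\theta$. Let $\eta^*,\zeta^*$ be the frame dual to $\eta,\zeta$. Define a $(1,0)$-form $\psi$ by requiring
$$\langle\varphi,\psi\rangle=\varphi(\bar c_1\eta^*+\bar c_2\zeta^*)$$
for all $\varphi$, and put $n=\int|\psi|^2\mu$. Then $|\psi|^2=|c_1|^2a+e|\bar c_2+\bar c_1\xi|^2$. So for the elliptic types $\psi=c_2e(\zeta+\xi\eta)$ and $n=\kappa$, while for Inoue surfaces $n=M/4+O(\sqrt M)$.

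Set $\theta^{(1)}=\psi/M$ in all cases, and
$$\theta^{(2)}=\begin{cases}\kappa c_2\zeta/M\\ c_1\eta\end{cases}\qquad
\lambda=\begin{cases}\sigma+2\kappa/M&\mbox{for the elliptic types,}\\ \sigma+1/2&\mbox{for Inoue surfaces.}\end{cases}$$
Finally let
$$J_1=\int|\theta-\theta^{(1)}|^2\mu,\qquad J_2=\int|\theta-\theta^{(2)}|^2ae\,\mu,\qquad J_3=M\int u\,\mu-1.$$
Since $\int a\,\mu\le M$, we have $\int(a-M)^2(aM)^{-1}\mu\le J_3$. Thus $J_3\ge0$, and by Cauchy--Schwarz
\begin{equation}\label{J3}
\int|a-M|\,\mu\le M\sqrt{J_3},\qquad\int e|\xi|^2\mu\le M\sqrt{J_3}.
\end{equation}
So every term in
$$\mathcal D=\int|\partial f|^2\mu+2J_1+\frac{2J_2}{\kappa V}+\frac{\sigma J_3}M+\lambda\left(\frac1V-\frac1M\right)$$
is non-negative.

\begin{prp}\label{mono}
We have $\int_0^\infty\mathcal D\,dt<\infty$. The ratios $M/V$ and $\exp(R)/V$ stay in a compact subset of $(0,\infty)$, and $M/A\to1$. For type $(E)$, $M=t/2+O(\sqrt t)$.
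\end{prp}

\pf We differentiate $V$, $M$ and $R$ in turn. From (\ref{dotomega}) and $\int\Delta f\,\omega^2=0$,
$$V'=\sigma+\frac2\kappa\int|\theta|^2ae\,\mu.$$
Apply (\ref{div}) to $\varphi=c_2\zeta$ for the elliptic types, where $g^{j\bar k}\partial_{\bar k}\varphi_j=-u$. This gives $\int\langle\varphi,\theta\rangle ae\,\mu=\kappa$, and we also have $\int|\varphi|^2ae\,\mu\le M$. For Inoue surfaces apply it to $\varphi=\partial\log y$, where $g^{j\bar k}\partial_{\bar k}\varphi_j=-u/4$. Then both integrals equal $\kappa/4$. Expanding $J_2$, we obtain in each case
\begin{equation}\label{Vdot}
V'\ge\lambda+2J_2/\kappa.
\end{equation}
In particular $M\ge V\ge c(1+t)$ except for type $(K)$.

Next, Stokes' theorem, (\ref{dotomega}) and (\ref{torsion}) give
\begin{equation}\label{Mdot}
M'=\sigma+2Y,\qquad Y=\re\int\langle\theta,\psi\rangle\mu.
\end{equation}

Since $2\mu=\exp(-f)\,\omega^2$, formula (\ref{div}) shows that for any function $F$
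\begin{equation}\label{drift}
\int\Delta F\,\mu=\int\langle\partial F,\partial f-\theta\rangle\mu.
\end{equation}
Also $\int\langle\partial f,\theta\rangle\mu=0$, because $\exp(-f)\,\partial f$ is $\partial$-exact. Hence
\begin{eqnarray*}
R'&=&\int(|\partial f|^2+2|\theta|^2+\sigma u)\,\mu\\
&=&\int|\partial f|^2\mu+2J_1+\frac{4Y}M-\frac{2n}{M^2}+\frac{\sigma(1+J_3)}M.
\end{eqnarray*}
In $\mathcal L'$ the terms in $Y$ cancel, and we are left with
$$\mathcal L'\le-\mathcal D+\frac{\sigma+2n/M-\lambda}M.$$
The last term is zero for the elliptic types and $O((1+t)^{-3/2})$ for Inoue surfaces. So $\mathcal D$ is integrable and $\mathcal L$ is bounded above. The bounds on the two ratios follow from (\ref{functional}).

For the growth of $M$, (\ref{Mdot}) gives
$$|M'-\sigma-2n/M|\le2\sqrt{nJ_1},$$
and $\int_0^t\sqrt{J_1}=o(\sqrt t)$ since $J_1$ is integrable. For $(E)$ this says at once that $M=t/2+O(\sqrt t)$.

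For $(K)$, (\ref{Vdot}) and $M\le CV$ give $M\ge c\sqrt{1+t}$. Integrating the inequality for $M'$ then gives $M\le C\sqrt{1+t}$. Thus $(M^2)'=4\kappa+O(\sqrt{(1+t)J_1})$, and $M^2=4\kappa t+o(t)$.

For Inoue surfaces $(\sqrt M)'\le C(1+t)^{-1/2}+C\sqrt{J_1}$, so $M\le C(1+t)$. Integrating the inequality once more, $M=(\sigma+1/2)t+o(t)$. In each case this is $M/A\to1$.

\subsection{Convergence in measure}

Call a time $s\ge1$ \emph{good} if
$$s\,\mathcal D(s)\le\left(\int_{s/2}^\infty\mathcal D\right)^{1/2}.$$
Then $s\mathcal D(s)\to0$ along good times. For each $\delta\in(0,1)$, the interval $[t,(1+\delta)t]$ contains a good time once $t$ is large. Otherwise, integrating over the interval would give $\int_t^\infty\mathcal D\ge(\log(1+\delta))^2$.

\begin{prp}\label{measure}
There are numbers $a_0(s),e_0(s)$, with $a_0/A$ and $e_0$ in a compact subset of $(0,\infty)$, such that as $s\to\infty$ through good times
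$$a/a_0\to1,\qquad e/e_0\to1,\qquad|\xi|/\sqrt A\to0,\qquad|\beta|/\sqrt A\to0$$
in $\mu$-measure.
\end{prp}

\pf In all cases $\lambda/V$ is comparable to $1/s$, so the last term of $\mathcal D$ shows that $V/M\to1$. Then (\ref{Bnorm}) gives $\int|\beta|^2\mu=o(A)$.

Apply the $L^1$ Poincar\'e inequality for the fixed metric $\omega_B+\omega_F$. The trace of $\omega$ with respect to this metric has integral at most $M+\kappa\le Cs$. So
$$\int|f-R|\,\mu\le C\left(s\int|\partial f|^2\mu\right)^{1/2}\to0.$$
Thus $ae/\exp R\to1$ in measure, and $\exp R$ is comparable to $A$.

If $\sigma>0$ then $J_3\to0$. The claims follow from (\ref{J3}), with $a_0=M$ and $e_0=\exp(R)/M$.

For type $(K)$ we use $J_1$ and $J_2$ instead. They show that $s|\theta^{(1)}-\theta^{(2)}|^2\to0$ in measure. But
$$|\theta^{(1)}-\theta^{(2)}|^2=\frac1{M^2}\left(\frac{(e-\kappa)^2}e+\frac{\kappa^2|\xi|^2}a\right)$$
and $M^2$ is comparable to $s$. So the claims hold with $e_0=\kappa$ and $a_0=\exp(R)/\kappa$.

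\section{A mean value inequality}

\subsection{Continuity}

We first turn gradient bounds for the unknown metric $\omega(t)$ into a modulus of continuity for a fixed metric.

\begin{lem}\label{modulus}
Let $F$ be a function on $X$ with $|\partial F|^2\le1/t$ in the metric $\omega(t)$. For small $r>0$ and large $t$, the oscillation of $F$ on any ball of radius $r$ for the metric $\omega_B+\omega_F$ is at most $C(\sqrt r+t^{-1/8}\log t)$.
\end{lem}

\pf Work on the universal cover, near a point of a fixed compact fundamental domain. Let $\omega_0$ be the form with constant coefficients in $(w,z)$ which agrees with $\hat\omega(t)$ at that point, and let $B_\ell$ be its ball of radius $\ell$. For $\ell\le c\sqrt A$, the metrics $\omega_0$ and $\hat\omega(t)$ are uniformly equivalent on $B_\ell$. Indeed $w$ varies there by $O(\ell/\sqrt A)$ and $\xi^0$ by $O(\ell)$, while $dw$ has length $O(1/\sqrt A)$.

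Let $\nu(\ell)$ be $\ell^2$ times the average of $\tr_{\omega_0}\omega$ over $B_\ell$. Since $\omega$ is positive and $\partial\db$-closed, $\nu$ is non-decreasing: this is Skoda's monotonicity formula \cite{Sk}. We claim that
\begin{equation}\label{morrey}
\nu(\ell)\le C(\ell\sqrt t+t^{3/4})\qquad\mbox{for }0<\ell\le c\sqrt A.
\end{equation}

Let $b(\ell)$ be the least $\mu$-measure of an $\hat\omega(t)$-ball of radius $\ell$ in $X$. Consider the lifts to $B_\ell$ of a point of $X$. Their Dirichlet domains, cut off at radius $\ell$, are disjoint, each has the volume of a ball of radius $\ell$ in $X$, and they lie in $B_{C\ell}$. This bounds the number of lifts. It follows that, for any function $Q\ge0$ on $X$, the average of $Q$ over $B_\ell$ is at most
$$\frac C{b(\ell)}\int Q\,\mu.$$
We apply this to $\tr_{\hat\omega}\omega=(a+e|\xi|^2)/A+e/\kappa$, whose integral is bounded by Proposition \ref{mono}.

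For type $(K)$, $b(c\sqrt A)$ is bounded below. So by monotonicity $\nu\le CA\le C\sqrt t$.

For Inoue surfaces, Lemma \ref{fibres} shows that $b(\ell)\ge c\ell/\sqrt t$ when $\ell\ge Ct^{1/4}$. This gives $\nu(\ell)\le C\ell\sqrt t$ in that range, and monotonicity deals with smaller $\ell$.

For type $(E)$, Lemma \ref{ebound} gives $\tr_{\hat\omega}\omega\le C+Q$, where $Q=(a-t/2+e|\xi|^2)/A$. Here $Q\ge0$ by (\ref{schwarz}), and $\int Q\mu\le C/\sqrt t$ by Proposition \ref{mono}. Since $b(\ell)\ge c\ell^2/t$ for $\ell\ge C$, we get $\nu(\ell)\le C(\ell^2+\sqrt t)$ in that range. Again monotonicity deals with smaller $\ell$. This proves (\ref{morrey}).

Now $|dF|^2_{\omega_0}\le C\tr_{\omega_0}\omega/t$. By the Poincar\'e inequality, the averages of $F$ over $B_\ell$ and $B_{\ell/2}$ differ by at most
$$C\sqrt{\nu(\ell)/t}\le C\bigl((\ell/\sqrt t)^{1/2}+t^{-1/8}\bigr).$$
Sum over dyadic scales from $\ell=Cr\sqrt A$ down to $\ell=t^{-C_3}$. There are $O(\log t)$ of these. If $C_3$ is large, the pointwise bounds of Proposition \ref{poly} show that $F$ oscillates by at most $1/t$ on the smallest ball. So the value of $F$ at the centre differs from its average over $B_{Cr\sqrt A}$ by at most $C(\sqrt r+t^{-1/8}\log t)$.

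Two points at distance at most $2r$ for $\omega_B+\omega_F$ have $\hat\omega$-distance $O(r\sqrt A)$. The Poincar\'e inequality on a ball containing both of their balls compares the two averages, with the same bound.

\subsection{Small sets}

We can now show that a set of small measure has little influence on a subsolution at later times.

\begin{prp}\label{mean}
Given $\delta,\epsilon\in(0,1)$ there are $\epsilon'>0$ and $s_0$ with the following property. Suppose that $s\ge s_0$, that $(1+\delta)s\le t\le2s$, and that $\Box F\le0$ on $X\times[s,t]$. If, for constants $L_0$ and $L>0$,
$$F(s)\le L_0+L,\qquad\mu\{F(s)>L_0\}\le\epsilon',$$
then $F(t)\le L_0+\epsilon L$.
\end{prp}

\pf Solve $\Box U=0$ with initial value $(F(s)-L_0)_+/L$ at time $s$. Then $0\le U\le1$ and $F\le L_0+LU$, so we must show that $U(t)\le\epsilon$. By (\ref{drift}),
$$\frac d{dt}\int U^2\mu=2\re\int U\langle\partial U,\partial f-\theta\rangle\mu-2\int|\partial U|^2\mu\le\frac12\int U^2|\partial f-\theta|^2\mu.$$
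The right hand side is at most
$$C\mathcal D+\frac C{M^2}\int U^2|\psi|^2\mu.$$
For the elliptic types $|\psi|^2/M^2=e/M^2\le C/s$. For Inoue surfaces
$$|\psi|^2\le CM+C(|a-M|+e|\xi|^2+e),$$
and by (\ref{J3}) the second term has integral at most $C(s\sqrt{s\mathcal D}+1)$. In both cases, on $[s,2s]$,
$$\frac d{dt}\int U^2\mu\le\frac Cs\int U^2\mu+C\left(\mathcal D+\sqrt{\mathcal D/s}+s^{-2}\right).$$
The integral of the last bracket over $[s,2s]$ tends to zero. Hence
$$\int U(t)^2\mu\le C\epsilon'+o(1)\qquad\mbox{as }s\to\infty.$$

On the other hand, Lemma \ref{grad} gives $|\partial U(t)|^2\le1/(\delta t)$. By Lemma \ref{modulus} there is a radius $r$, depending only on $\delta$ and $\epsilon$, such that for large $t$ the function $U(t)$ oscillates by at most $\epsilon/2$ on balls of radius $r$. If $U(t)>\epsilon$ somewhere, then $\int U(t)^2\mu\ge c\epsilon^2r^4$. This is impossible when $\epsilon'$ is small and $s$ is large.

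\section{Convergence}

We finish the proof of Theorem \ref{sharp} by applying Proposition \ref{mean} three times. Throughout, $s$ is a large good time. By Proposition \ref{measure} there is a fixed constant $C$ such that, for both pairs,
\begin{equation}\label{typical}
\sqrt A/C\le H\le C\sqrt A,\qquad|Z|\le\sqrt A
\end{equation}
at time $s$, outside a set whose measure tends to zero.

\subsection{The lower bound}

Put $L(t)=\sup_X\left(\log(\sqrt A/H)\right)_+$. Given a large $t$, choose a good time $s\in[t/2,2t/3]$. By (\ref{super}) the function $\log(\sqrt{A(s)}/H)$ is a subsolution. So Proposition \ref{mean} and (\ref{typical}) give
$$L(t)\le C+L(s)/2.$$
Since $L$ is bounded on finite intervals, it is bounded. Thus $\rho,h\ge c\sqrt A$ for all time, and Lemma \ref{doubling} now applies to all four types.

\subsection{The upper bound}

Fix $\delta\in(0,1/2)$, to be chosen shortly. In this subsection constants $C$ do not depend on $\delta$. Suppose that $N(s)\ge1/\delta$, and take $\Lambda^2=\delta A(s)N(s)$. At time $s$ we have, for both pairs,
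$$\exp F_\Lambda\le C\sqrt{A(s)}\,N(s)$$
everywhere. By (\ref{typical}), we also have
$$\exp F_\Lambda\le C\delta\sqrt{A(s)}\,N(s)$$
outside a set of small measure. The logarithms of these two bounds differ by $\log(1/\delta)$.

On $[s,2s]$, Lemma \ref{doubling} gives $\Box F_\Lambda\le C/(\delta s)$. Apply Proposition \ref{mean} to $F_\Lambda-C(t-s)/(\delta s)$ on the interval $[s,(1+\delta)s]$, with $\epsilon$ so small that $\epsilon\log(1/\delta)\le1$. For large $s$ it yields
$$N((1+\delta)s)\le C\delta N(s).$$
By Lemma \ref{doubling} again, $N(t)\le CC_1\delta N(s)$ for $3s/2\le t\le2s$. Choose $\delta$ so that $CC_1\delta\le1/2$.

If instead $N(s)<1/\delta$, then $N(t)\le C_1/\delta$ on the same interval. So for every large $t$ there is an $s\in[t/2,2t/3]$ with
$$N(t)\le\max\{N(s)/2,\ C_1/\delta\}.$$
Therefore $N$ is bounded.

\subsection{The limit}

The functions $a/A$, $e$ and $|\xi|^2/A$ are now uniformly bounded, so the convergence in Proposition \ref{measure} holds in $L^1$. The identities
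$$\int e\,\mu=\kappa,\qquad\int(a+e|\xi|^2)\,\mu=M-C_*$$
together with $M/A\to1$ show that $e_0\to\kappa$ and $a_0/A\to1$ along good times.

Take $\Lambda=\sqrt{\kappa A(s)}$ for the even pair and $\Lambda=\sqrt{A(s)/\kappa}$ for the odd pair, and consider
$$P=F_\Lambda-\log2\Lambda=\log\left(1+\frac{(H-\Lambda)^2+|Z|^2}{2H\Lambda}\right).$$
At time $s$ this function is uniformly bounded and tends to zero in measure. On $[s,2s]$ it satisfies $\Box P\le C/s$, by (\ref{error}).

Let $\delta\in(0,1/2)$ be arbitrary. For large $t$ choose a good time $s$ with $1+\delta\le t/s\le1+2\delta$. Proposition \ref{mean}, applied to $P-C(t-s)/s$ with $L_0=\epsilon=\delta$, gives $P(t)\le C\delta$. Also $A(t)/A(s)=1+O(\delta)$. Since $\delta$ was arbitrary,
$$\frac\rho{\sqrt{\kappa A}}\to1,\qquad\frac h{\sqrt{A/\kappa}}\to1,\qquad\frac{|\xi|}{\sqrt A}\to0,\qquad\frac{|\beta|}{\sqrt A}\to0$$
uniformly on $X$ as $t\to\infty$. Thus $a/A\to1$ and $e\to\kappa$, and the form $\xi\eta$ has $\hat\omega$-length tending to zero. This proves Theorem \ref{sharp}, and with it Theorem \ref{main}.

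\vskip .25cm
\noindent{\bf Remarks:}

\noindent 1. The model depends on the initial metric only through $\kappa$. By the proof of Lemma \ref{Bfield}, this number is the Dolbeault class of $\partial\omega$, measured against that of $\partial\omega_F$. So the class which twists $T\oplus T^*$ is the only part of the initial data that survives at leading order.

\noindent 2. On an Inoue surface the slope of $A$ is $\sigma+1/2$. The constant $\sigma$ is the contribution of the curvature of the canonical bundle. The extra $1/2$ comes from the torsion, through (\ref{Vdot}), and Theorem \ref{sharp} shows that this lower bound for the growth of the volume is attained asymptotically by every solution.

\end{document}
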